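\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Positive entropy and exponential divergence of trajectories\\ for the extended KdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the \emph{extended KdV equation} (KdV2) is chaotic for every sufficiently large spatial period. Arbitrarily close to a flat surface it has compact invariant sets of positive topological entropy, and every trajectory in these sets has a positive Lyapunov exponent. The result holds for the full equation and for all times.
\end{abstract}

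\section{Introduction}

Long waves of small amplitude on shallow water are described, to first order in the amplitude parameter $\alpha$ and the dispersion parameter $\beta$, by the Korteweg--de Vries equation
\[
\eta_t+\eta_x+\tfrac32\alpha\eta\eta_x+\tfrac16\beta\eta_{xxx}=0 .
\]
This equation is integrable, and its spatially periodic solutions are almost periodic in time. At the next order Marchant and Smyth \cite{MS} obtained the \emph{extended KdV equation} (KdV2),
\begin{equation}\label{kdv2}
\eta_t+\eta_x+\tfrac32\alpha\eta\eta_x+\tfrac16\beta\eta_{xxx}-\tfrac38\alpha^2\eta^2\eta_x
+\alpha\beta\left(\tfrac{23}{24}\eta_x\eta_{xx}+\tfrac5{12}\eta\eta_{xxx}\right)+\tfrac{19}{360}\beta^2\eta_{xxxxx}=0 .
\end{equation}
It has an exact soliton \cite{KRI}, but volume is its only known exact invariant \cite{KRIR}. Karczewska and Rozmej \cite{KR} integrated (\ref{kdv2}) numerically with periodic boundary conditions. For initial depressions they saw neighbouring trajectories separate exponentially over a finite time, and they put forward the hypothesis that KdV2 exhibits deterministic chaos.

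Chaos has been proved for several dissipative equations: the perturbed Schr\"odinger \cite{Li}, Kuramoto--Sivashinsky \cite{WZ} and forced Navier--Stokes \cite{Ca} equations. There the high modes are damped. The closest results without damping are those of Giuliani, Guardia, Martin and Pasquali \cite{GGMP} for wave, beam and Hartree equations, and of Baldi, Giuliani, Guardia and Haus \cite{BGGH} for the Kirchhoff equation. These authors find a horseshoe in a normal form, and the full equation follows it for a long but \emph{finite} time. Such a statement does not imply positive entropy. For KdV2 there is a further obstacle: no conserved energy is available to bound the solution.

In the next section we prove the hypothesis for all times. As in \cite{GGMP,BGGH}, we start from weakly coupled resonant groups of modes. One mode performs a sequence of bursts, each with a sign $\pm1$. The bursts excite infinitely many undamped modes, so we do not attempt to realize every sequence of signs. Instead we alternate steps of a KAM iteration with steps that discard sequences. On the remaining sequences the excitations cancel, and little entropy is lost.

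Several tools are borrowed. The reduction of derivatives follows \cite{BBM,BD}; for related cancellations in fifth-order KdV equations see \cite{KT}. We use the parameterization method \cite{CFL}, symmetric orbits of reversible systems \cite{De}, Melnikov's method \cite{Me} and the KAM scheme of \cite{Mo,Po}. Nested families of words of positive entropy appear in \cite{Gr}, and the pigeonhole argument is modelled on discrepancy theory \cite{Be}.

\section{Chaotic motions of the KdV2 equation}

For two $L$-periodic solutions we use the distances of \cite{KR},
\[
M_p(t)=\int_0^L|\eta_1(x,t)-\eta_2(x,t)|^p\,dx,\qquad p=1,2 .
\]

\begin{theorem}\label{main}
Let $\alpha,\beta>0$. For every sufficiently large $L$ there is a level $\eta_L\le0$, $\eta_L=O(1/L)$, which is zero when $L$ is a multiple of a certain $L_*$, with the following property. For every integer $s\ge5$ there is $C$ such that, for all small $\ep>0$, equation (\ref{kdv2}) has a set $\mathcal K$ of $L$-periodic profiles which is compact in $C^s$, is invariant for all $t\in\mathbb R$, and satisfies:
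\begin{enumerate}
\item[(i)] All profiles in $\mathcal K$ have the same negative volume, and $\|\eta-\eta_L\|_{C^s}\le C\ep$.
\item[(ii)] The flow on $\mathcal K$ has topological entropy at least $\ep/(C|\log\ep|)$. This remains true if profiles that differ by a translation are identified.
\item[(iii)] There are $\lambda\in[\ep/C,C\ep]$ and $C_\ep$ such that every trajectory $\eta_1$ in $\mathcal K$ has a perturbation $\phi$ of zero volume for which the solutions with $\eta_2(x,0)=\eta_1(x,0)+\delta\phi(x)$ obey
\[
C_\ep^{-1}e^{p\lambda t}\le\lim_{\delta\to0}\frac{M_p(t)}{M_p(0)}\le C_\ep e^{p\lambda t}\qquad\text{for all }t\ge0,\quad p=1,2 .
\]
\end{enumerate}
\end{theorem}

\subsection{Removal of derivatives from the nonlinearity}

Let $\bar\eta$ be the mean of $\eta$, let $\kappa>0$, and put $\alpha\eta=\alpha\bar\eta+\frac{19}{360}\kappa^4u$. Pass to a uniformly moving frame and take $-\kappa x/\sqrt\beta$ and $\frac{19}{360}\kappa^5t/\sqrt\beta$ as the new $x$ and $t$. We obtain
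\begin{equation}\label{u}
u_t=\mathcal F(u):=\partial_x\Big[u_{xxxx}+\chi u_{xx}+\tfrac{q_0}2u^2+\kappa^2\big(\tfrac5{12}uu_{xx}+\tfrac{13}{48}u_x^2\big)-\tfrac{19}{2880}\kappa^4u^3+\tfrac{157}{2880}\kappa^4\langle u^2\rangle u\Big],
\end{equation}
where $\chi=(60+150\alpha\bar\eta)/(19\kappa^2)$, $q_0=\frac32-\frac34\alpha\bar\eta$, and $\langle\cdot\rangle$ is the spatial mean. The last term has been added for convenience. It only translates each solution by a time-dependent amount. The equation is \emph{reversible}: it is invariant under $(x,t)\mapsto(-x,-t)$.

Our parameters are $\kappa$ near $\kappa_*=\sqrt{12/19}$ and $\chi$ near $5$. The point $(\kappa_*,5)$ corresponds to $\bar\eta=0$. The linear part $\mathcal L=\partial_x^5+\chi\partial_x^3$ has the frequencies $\Omega(k)=k^5-\chi k^3$. The quadratic part is $\frac{ik}2\sum_{l+m=k}Q(l,m)u_lu_m$, where
\begin{equation}\label{Q}
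Q(k,l)=q_0-\kappa^2\big(\tfrac5{12}(k^2+l^2)+\tfrac{13}{24}kl\big),\qquad Q|_{(\kappa_*,5)}=\tfrac1{38}(57-10k^2-10l^2-13kl).
\end{equation}
The period will be $2\pi n$, so that $k\in\frac1n\mathbb Z\setminus\{0\}$. Let $\ell^1_s$ have the norm $\|u\|_s=\sum(1+|k|)^s|u_k|$. For an integer $\rho$ and $c\in\mathbb C^{2\rho+1}$ write $\mathcal D(c)=\sum_{j=0}^{2\rho}c_j\partial_x^{-j}$.

\begin{lemma}\label{reg}
Given $\rho$, let $s$ be large. There is an analytic change of variables $w=\Phi(u)$ near $0\in\ell^1_s$, tangent to the identity, which turns (\ref{u}) into
\begin{equation}\label{w}
w_t=\mathcal Lw+\mathcal D(c(w))w+\mathcal R(w).
\end{equation}
The maps $c:\ell^1_s\to\mathbb C^{2\rho+1}$ and $\mathcal R:\ell^1_s\to\ell^1_{s+2\rho}$ are analytic, also in $\chi$, and are $O(\|w\|_s^2)$. Reality, translation invariance and reversibility hold for each term. The map $\Phi$ does not change the modes $|k|\le400$, and it fixes every $u$ supported on them.
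\end{lemma}

\begin{proof}
Let $\Pi_fv$ be the part of $fv$ formed by the products $f_jv_l$ with $|l|>800$ and $|j|\le|l|/2$. The operator $\Pi_f$ is bounded on every $\ell^1_s$ if $f\in\ell^1_0$, and $\partial\Pi_f=\Pi_f\partial+\Pi_{f_x}$. If $f,g\in\ell^1_r$, then $\Pi_f\Pi_g-\Pi_{fg}$ gains $r$ derivatives. Indeed, the two cut-offs differ only where $|l|$ is bounded by a multiple of one plus the frequencies of $f$ and $g$. For the same reason
\[
\mathcal F(u)=\mathcal Lu+\sum_{j=0}^3\Pi_{p_j}\partial^ju
\]
up to a remainder in $\ell^1_{2s-6}$. Here the $p_j$ are the coefficients of the linearized nonlinearity, with $\langle u^2\rangle$ frozen:
\[
p_3=\tfrac5{12}\kappa^2u,\quad p_2=\tfrac{23}{24}\kappa^2u_x,\quad p_1=q_0u+\tfrac{23}{24}\kappa^2u_{xx}-\tfrac{57}{2880}\kappa^4u^2+\tfrac{157}{2880}\kappa^4\langle u^2\rangle .
\]
We look for $B=1+\sum_{j=1}^{2\rho+4}b_j\partial^{-j}$ and $x$-independent $c_j$ such that
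\[
B_t+B\Big(\mathcal L+\sum p_j\partial^j\Big)=\Big(\mathcal L+\sum_{j=-3}^{2\rho}c_j\partial^{-j}\Big)B
\]
as formal series, down to order $-2\rho$. Time derivatives of $u$ are replaced by $\mathcal F(u)$. The terms of order $4-j$ express $5b_j'+c_{j-4}$ through known quantities, and this determines $c_{j-4}$ and a function $b_j$ of zero mean. The first three equations give
\begin{gather*}
5b_1'=p_3,\qquad 5b_2'=p_2+b_1p_3-10b_1'',\qquad c_{-3}=c_{-2}=0,\\
c_{-1}=\langle p_1+b_1(p_2-p_3')+b_2p_3\rangle=\langle p_1-p_3^2/5\rangle=0 .
\end{gather*}
Put $\Phi(u)=u+\sum\Pi_{b_j(u)}\partial^{-j}u$. The $b_j$ and $c_j$ are polynomial maps of $u$ that lose a number of derivatives depending only on $\rho$. So for large $s$ the rules above give (\ref{w}). The construction respects the symmetries. Each $c_j$ is translation invariant and $\langle u\rangle=0$, so $c_j$ has no linear part.
\end{proof}

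Equation (\ref{w}) is semilinear. Hence small solutions are unique and depend differentiably on their data. Since $\Phi$ is also invertible in $\ell^1_{s-5}$, mild solutions of (\ref{w}) give classical solutions of (\ref{u}).

\subsection{Two resonant triads}

For $\chi=5$ we have
\begin{align}
\Omega(k+l)-\Omega(k)-\Omega(l)&=5kl(k+l)(k^2+kl+l^2-3),\label{tri}\\
\Omega(k+l+m)-\Omega(k)-\Omega(l)-\Omega(m)&=\tfrac52(k+l)(k+m)(l+m)\nonumber\\
&\qquad\times\big[k^2+l^2+m^2+(k+l+m)^2-6\big].\label{qua}
\end{align}
We use the resonance $1+1=2$, with $k_1=1$ and $k_2=2$, and a second triad on the ellipse
\[
k_3+k_4+k_5=0,\qquad k_3^2+k_3k_4+k_4^2=3 .
\]
It will lie close to $k^*=\big(-\frac13,\frac{1+\sqrt{105}}6,\frac{1-\sqrt{105}}6\big)$. On the five amplitudes $a\in\mathbb C^5$ the torus $\mathbb T^3$ acts by
\[
R_\theta=\operatorname{diag}\big(e^{i\theta_1},e^{2i\theta_1},e^{i\theta_2},e^{i\theta_3},e^{-i(\theta_2+\theta_3)}\big).
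\]
A monomial in $a,\bar a$ has \emph{type} $\ell\in\mathbb Z^3$ if $R_\theta$ multiplies it by $e^{i\ell\cdot\theta}$. The ten types of the $a_j$ and $\bar a_j$ are called \emph{principal}. The \emph{length} of a type is the least degree of a monomial of that type. For $\chi=5$ put
\[
\theta_*=(\Omega(1),\Omega(k_3),\Omega(k_4)),\qquad k(\ell)=\ell\cdot(1,k_3,k_4),\qquad d(\ell)=\ell\cdot\theta_*-\Omega(k(\ell)).
\]

For $\ell\neq0$, the function $k(\ell)$ does not vanish identically on the ellipse. Neither does $d(\ell)$, unless $\ell$ is principal. To see this, write $k_3=t+1/t$ and $k_4=e^{2\pi i/3}t+e^{-2\pi i/3}/t$, and set $z=\ell_2+e^{2\pi i/3}\ell_3$. With $\mathcal C(k)=k^5-5k^3+5k$,
\[
d(\ell)=\ell_1+\bar zt^5+zt^{-5}-\mathcal C(\ell_1+zt+\bar z/t).
\]
Suppose $d(\ell)\equiv0$. If $z=0$, then $\ell_1\in\{\pm1,\pm2\}$. If $z\ne0$, the coefficients of $t^5$ and $t^4$ give $|z|=1$ and $\ell_1=0$. These are exactly the principal types.

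Call a point of the ellipse \emph{admissible} if it is rational and is not a zero of any of these nontrivial functions with $\ell$ of length at most $120$. The ellipse contains $(1,1)$, so admissible points are dense. For such a point let $n$ be the common denominator of $k_3$ and $k_4$.

At an admissible point there are polynomials $W=\sum_{j\le60}W_j$ and $X=\sum_{j\le60}X_j$, analytic in $\chi$ near $5$, with $W_1=\sum(a_je^{ik_jx}+\text{c.c.})$ and
\begin{equation}\label{par}
DW(a)X(a)=\mathcal F(W(a))+O(|a|^{61}).
\end{equation}
They are found degree by degree. A monomial of type $\ell$ carries the factor $e^{ik(\ell)x}$. If $\ell$ is principal, the term is put into $X$. If $\ell=0$, it vanishes because $\mathcal F$ is an $x$-derivative. Otherwise it is put into $W$, after division by $i(d(\ell)+O(\chi-5))$. The field $X$ commutes with $R_\theta$ and is reversed by $a\mapsto\bar a$.

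\begin{lemma}\label{pole}
Let $(\kappa,\chi)=(\kappa_*,5)$. As the triad tends to $k^*$, the fields $X_2,X_3,X_4$ and their $\chi$-derivatives stay bounded. For $\ell^*=(2,2,0)$, the type of $a_2a_3^2$, we have $d(\ell^*)\to0$ and
\[
d(\ell^*)X_5\longrightarrow Y=\big(0,\ ic'|a_3|^4a_2,\ ic''|a_2|^2|a_3|^2a_3,\ 0,\ 0\big),\qquad c'>0,\quad c''\in\mathbb R .
\]
\end{lemma}

\begin{proof}
Multiplication by a monomial of degree $j$ changes the length by at most $j$. Therefore $X_2,X_3,X_4$ involve only divisors of length two. Divisors of length three enter $X_5$ only through $W_3$, and linearly. By (\ref{tri}), the divisors of length two are nonzero at $k^*$.

For length three we use (\ref{qua}) at $k^*$. If one of the three linear factors vanishes, the type is principal. Suppose that the bracket vanishes. Write the inputs $k,l,m$ and the number $-(k+l+m)$ as $(r_i+s_i\sqrt{105})/6$, with integers $r_i\equiv s_i\pmod2$. Then $\sum r_i^2+105\sum s_i^2=216$ and $\sum s_i=0$.

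If some $s_i\neq0$, then exactly two are nonzero and $\sum r_i^2=6$. The other two $r_i$ are then $\pm2$ and $0$, so the inputs form the second triad and $\ell=0$. If all $s_i=0$, measure wave numbers in units of $\frac13$. The inputs lie in $\{\pm1,\pm3,\pm6\}$, and the squares of their three pair sums add up to
\[
54=1+4+49=9+9+36=4+25+25 .
\]
These are all the representations of $54$. They give the quartets $\pm(5,-4,-3,2)$, $\pm(6,-3,-3,0)$ and $\pm(6,-1,-1,-4)$. The first has too few possible inputs, the second has $\ell=0$, and the third has $\ell=\pm\ell^*$.

On a resonant quartet, $k^2+kl+l^2-3=-m(k+l+m)$. Eliminating the quadratic terms by (\ref{tri}) gives the cubic coefficient $i(k+l+m)\mathcal T$, halved when two inputs coincide, where
\[
\mathcal T(k,l,m)=\frac{Q(k,l)Q(k+l,m)+\text{cyclic}}{5klm(k+l+m)}-\frac{19}{480}\kappa^4 .
\]
For both $(2,-\frac13,-\frac13)$ and $(\frac43,\frac13,\frac13)$ the denominator is $\frac{40}{27}$. By (\ref{Q}), every value of $Q$ that occurs exceeds $\frac12$. So both amplitudes $\mathcal T',\mathcal T''$ exceed $\frac{81}{160}-\frac3{190}>0$.

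The singular part of $W_3$ is thus a wave of wave number $\frac43$ and amplitude $\frac23\mathcal T'a_2a_3^2/d(\ell^*)$. It enters $X_5$ as a free wave would enter $X_3$. By the enumeration above, it acts only on $a_2$, together with $\bar a_3^2$, and on $a_3$, together with $\bar a_2\bar a_3$. This gives $Y$, with $c'=\frac23\mathcal T'\mathcal T''$.
\end{proof}

Now put $\chi=5-\ep\nu$. The substitution $a\to\ep R_{\theta_*t}a$, $\tau=\ep t$ turns $X$ into a field $X^\ep$ which is analytic in $(\ep,\nu)$. At $\ep=0$ the two triads decouple:
\begin{equation}\label{X0}
a_1'=i\nu a_1+ig_1\bar a_1a_2,\qquad a_2'=8i\nu a_2+ig_2a_1^2,\qquad a_j'=i\nu k_j^3a_j+ig_j\bar a_i\bar a_l ,
\end{equation}
where $\{i,j,l\}=\{3,4,5\}$. Here $g_1=Q(2,-1)$, $g_2=Q(1,1)$ and $g_j=k_jQ(k_i,k_l)$. On a resonant triad (\ref{Q}) gives $38Q=27-3kl\ge24$. Hence $g_1,g_2>0$ and $g_3g_4g_5\neq0$. We take $\nu$ near $1$, so that $\Delta=\nu\sum_{j\ge3}k_j^3=3\nu k_3k_4k_5>0$.

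\subsection{A transverse homoclinic orbit}

Take the field (\ref{X0}) at $k^*$, $\kappa_*$, $\nu=1$. In this subsection $X$ is any nearby polynomial field of degree at most $60$ with the same symmetries. Take $y=(y_2,\dots,y_5)$ near $y^*=(5/g_1,r,r,r)$, where $r>0$ is small and fixed.

The space $a_1=0$ is invariant, because $R_{(\pi,0,0)}$ only changes the sign of $a_1$. On the orbit of $(0,y)$ the angle $\arg(a_3a_4a_5)$ increases, at a rate close to $\Delta$. When it equals $0$ or $\pi$, the point is real up to some $R_\theta$. By reversibility the orbit therefore has the form
\[
R_{\varpi\tau}Z(\varpi_0\tau;y),\qquad Z(\phi+2\pi)=Z(\phi),\qquad Z(-\phi)=\overline{Z(\phi)},\qquad \varpi=(\varpi_1,\varpi_2,\varpi_3).
\]
The variables $(\phi,\theta,y)$ are local coordinates on $a_1=0$.

For (\ref{X0}) we have $\varpi_1=4\nu$. Second-order perturbation theory in $r$ gives
\begin{equation}\label{beat}
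|a_3|^4=\text{const}-4g_3\Delta^{-1}r^5\cos\varpi_0\tau+O(r^6),
\end{equation}
and it gives the mean frequency of $a_j$, $j=3,4,5$, as
\[
\nu k_j^3-\frac{g_3g_4g_5}{\Delta}\sum_{i\in\{3,4,5\}\setminus\{j\}}\frac{y_i^2}{g_i}+O(r^3).
\]
The remainder is analytic in the $y_i/r$. The first two of these frequencies are $\varpi_2$ and $\varpi_3$, and the sum of all three is $\varpi_0$. The $3\times3$ matrix with zeros on the diagonal and ones elsewhere is invertible. Hence, for small $r$,
\begin{equation}\label{twist}
\det\frac{\partial(\varpi_0,\varpi_2,\varpi_3)}{\partial(y_3,y_4,y_5)}\ne0 .
\end{equation}

In the $a_1$-plane the orbit has Floquet exponents $\pm\gamma$, with periodic Floquet vectors $f_+(\phi)$ and $f_-(\phi)=\overline{f_+(-\phi)}$. For (\ref{X0}), $\gamma^2=g_1^2y_2^2-9\nu^2$, and there is the homoclinic solution
\begin{equation}\label{hom}
a_1=\frac{\gamma}{\sqrt{g_1g_2}}e^{4i\nu\tau}\sech\gamma\tau,\qquad a_2=\frac1{g_1}e^{8i\nu\tau}(3\nu+i\gamma\tanh\gamma\tau).
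\end{equation}

We use Poincar\'e's theorem (see \cite{CFL}). If a fixed point of an analytic map has exactly one multiplier outside the closed unit disc, then it has an analytic unstable curve on which the map is linear, and this curve depends analytically on parameters. Apply it to the period map composed with $R_{-2\pi\varpi/\varpi_0}$. We obtain solutions
\begin{equation}\label{unst}
R_{\theta+\varpi\tau}U(\phi+\varpi_0\tau,\varsigma e^{\gamma\tau};y),
\end{equation}
where $U$ is analytic, $2\pi$-periodic in $\phi$, and $U=Z+\varsigma f_++O(\varsigma^2)$.

For (\ref{X0}), the five-dimensional manifold (\ref{unst}) meets $\mathbb R^5$ transversally at the point $\tau=0$ of (\ref{hom}). Indeed, the three phases of $a_3,a_4,a_5$ are free, and the rotation $\theta_1$ and the time shift in (\ref{hom}) move $\Im a_1$ and $\Im a_2$ independently. So the intersection persists. It gives a solution $H(\tau)=\overline{H(-\tau)}$, analytic in $(X,y)$, with
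\[
H(\tau)=R_{\varpi\tau\pm\psi}\big[Z(\varpi_0\tau\pm\psi_0)+O(e^{-\gamma|\tau|})\big],\qquad\tau\to\pm\infty .
\]
For (\ref{X0}) the phase shift is $\psi_1=\frac12\arctan(\gamma/3\nu)$, so $\partial\psi_1/\partial y_2\ne0$.

Let $V$ be the solution of the variational equation along $H$ which is asymptotic to $e^{\gamma\tau}R_{\varpi\tau-\psi}f_+(\varpi_0\tau-\psi_0)$ as $\tau\to-\infty$. Variation of constants gives a real number $\mu=\mu(X,y)$ such that
\begin{equation}\label{mu}
V(\tau)=e^{\gamma\tau}R_{\varpi\tau+\psi}\big[\mu f_+(\varpi_0\tau+\psi_0)+O(e^{-\gamma\tau/2})\big],\qquad\tau\to+\infty .
\end{equation}
These estimates are uniform and may be differentiated in the parameters.

Let $\mathcal W$ be the Wronskian of the ten solutions $H'$, $\partial_\theta R_\theta H|_{\theta=0}$, $\partial_yH$, $V(\tau)$, $\overline{V(-\tau)}$. Let $\mathcal W_+$ be the corresponding Wronskian along the limiting orbit $H_+$, formed with $f_\pm$. It is periodic and nonzero, and $\mathcal W/\mathcal W_+\to\mu$. By Liouville's formula,
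\[
\mu=\frac{\mathcal W(0)}{\mathcal W_+(0)}\exp\int_0^\infty\big[\operatorname{div}X(H)-\operatorname{div}X(H_+)\big]d\tau .
\]
Thus $|\mathcal W(\tau)|\asymp|\mu|$ for all $\tau$. For large $\tau$ the integrand is a series in $e^{(im\varpi_0-j\gamma)\tau}$ with $j\ge1$. Termwise integration shows that $\mu$ is analytic in $(X,y)$.

\begin{lemma}\label{mel}
There is an admissible triad such that, for every $\kappa$ near $\kappa_*$, one has $|\mu(X^\ep,y)|\asymp\ep^j$ for some $j\in\{1,2,3\}$. This holds uniformly on a complex neighbourhood of a real point $(y,\nu)$ close to $(y^*,1)$.
\end{lemma}

\begin{proof}
Suppose that the equations for $a_1,a_2$ are those of (\ref{X0}). Then the first two components of $V$ are proportional to the time derivative of (\ref{hom}), taken in the rotating frame. They decay, so $\mu=0$. In particular $\mu(X^0,y)=0$, and the $a_3$-component of $Y$ does not contribute to $D_X\mu\cdot Y$.

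Next add $i\delta|a_3|^4a_2$ to the equation for $a_2$. The second triad is then autonomous, and $V$ has no component in it. The function $\mathcal E=g_1\Re(a_2\bar a_1^2)-3\nu|a_1|^2$ satisfies $\mathcal E'=\frac\delta2|a_3|^4(|a_1|^2)'$. Therefore
\[
\frac d{d\tau}\big(D\mathcal E\cdot V\big)=\frac\delta2|a_3|^4\frac d{d\tau}\big(D|a_1|^2\cdot V\big).
\]
The quantity $D\mathcal E\cdot V$ tends to $0$ at $-\infty$. At $+\infty$ it equals $\mu b(\tau)$ up to an exponentially small error, where $b$ is periodic. For $\delta=0$ the function $b$ is a nonzero constant, because $\mathcal E$ is a nondegenerate quadratic form in $a_1$ whose null lines are spanned by $f_\pm$.

Integrate up to a finite time, differentiate at $\delta=0$, and let that time tend to infinity. We find that $\partial_\delta\mu$ is a nonzero multiple of $\int|a_3|^4(\sech^2\gamma\tau)''d\tau$. By (\ref{beat}) this integral equals
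\[
\frac{4g_3r^5}{\Delta}\,\frac{\pi\varpi_0^3}{\gamma^2\sinh(\pi\varpi_0/2\gamma)}+O(r^6)\ne0 .
\]
Hence $D_X\mu\cdot Y\neq0$.

The coefficient of $\ep^3$ in $\mu(X^\ep,y^*)$ is $D_X\mu\cdot X_5$ plus terms that involve only $X_2,X_3,X_4$ and their $\chi$-derivatives. By Lemma \ref{pole} it is unbounded as the triad tends to $k^*$. Fix an admissible triad near $k^*$ for which it is nonzero. It stays nonzero for $\kappa$ near $\kappa_*$. Finally, take the first coefficient in $\ep$ that does not vanish identically in $(y,\nu)$, and a point where it is nonzero.
\end{proof}

From now on the triad, $n$, $\kappa$ and this base point $(y,\nu)$ are fixed, and $X=X^\ep$.

\subsection{Coordinates along a sequence of bursts}

Let $J=\lceil C_*|\log\ep|\rceil$, with a large constant $C_*$, and put
\[
T=(4\pi J-2\psi_0)/\varpi_0,\qquad\hat\psi=\varpi T+2\psi,\qquad\mathfrak s=\operatorname{sign}\mu,\qquad E(\varphi)=|\mu|^{-\varphi-1/2}e^{-\gamma T\varphi}V(T\varphi).
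\]
These depend analytically on $(y,\nu)$. On a neighbourhood of $|\varphi|\le\frac34$ define
\[
\Gamma(\varphi,\theta,y,q)=R_{\theta-\hat\psi\varphi}\big[H(T\varphi)+q_+E(\varphi)+\mathfrak sq_-\overline{E(-\varphi)}\,\big].
\]
We have $|E|\le C|\mu|^{-5/4}\ll\ep^{-4}$. At $q=0$ we have $|\det D\Gamma|=T|\mathcal W|/|\mu|\asymp T$. Hence $|D\Gamma^{-1}|\le\ep^{-8}$ for $|q|\le\ep^{20}$. Since $V$ solves the variational equation, the field $X^\ep$ takes the form
\begin{equation}\label{chart}
\varphi'=1/T,\qquad\theta'=\hat\psi/T,\qquad y'=0,\qquad q_\pm'=\pm\big(\gamma+T^{-1}\log|\mu|\big)q_\pm,
\end{equation}
up to $O(\ep^{-16}|q|^2)$.

For $|x|\le\frac14$ put
\[
\Gamma^0(x,q)=R_{\theta-2\psi x}\big[Z+q_+|\mu|^{-x}f_++q_-|\mu|^xf_-\big](\varpi_0Tx).
\]
By the choice of $T$ and by (\ref{mu}), the map $\Gamma$ equals $\Gamma^0(x,q)$ at $\varphi=x-\frac12$ and $\Gamma^0(x,\mathfrak sq)$ at $\varphi=x+\frac12$. The error is $O(\ep^{-4}e^{-\gamma T/8})$, which is $o(\ep^{61})$ if $C_*$ is large.

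All these functions are holomorphic, and bounded by $e^{CT}$, within a distance $c/T$ of the real domain in $(\varphi,y,\nu)$. For $H$ this follows from (\ref{unst}), and for $V$ from Gronwall's inequality. By the two-constants theorem, the real upper bounds persist up to a constant factor within the distance $T^{-2}$. By Cauchy's inequality, the bound on $D\Gamma^{-1}$ persists within the distance $T^{-3}$.

For a sequence $\sigma\in\{\pm1\}^{\mathbb Z}$ let
\[
\Gamma_j=\operatorname{diag}(\sigma_j,1,1,1,1)\,\Gamma\big(\varphi-j-\tfrac12,\theta,y,\sigma_j\mathfrak s^jq\big).
\]
Since $Z$ has no $a_1$-component and the $f_\pm$ have no other, $\Gamma_j-\Gamma_{j-1}=O(\ep^{61})$ near $\varphi=j$. For $j<\Re\varphi<j+1$ define
\[
\Gamma^\sigma=\Gamma_j+\sum_{l\in\mathbb Z}\frac1{2\pi i}\int_{l-iT^{-3}}^{l+iT^{-3}}\frac{e^{-(\varphi'-\varphi)^2}}{\varphi'-\varphi}\,(\Gamma_l-\Gamma_{l-1})(\varphi')\,d\varphi' .
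\]
By the Plemelj formula $\Gamma^\sigma$ is holomorphic on the whole strip $|\Im\varphi|<T^{-3}/2$. It differs from $\Gamma_j$ by $O(\ep^{60})$, together with its first derivatives. Its dependence on a distant symbol $\sigma_l$ is $O(\ep^{60}e^{-|\Re\varphi-l|})$.

The map $\Gamma^\sigma$ commutes with $R_\theta$. It is unchanged when $\sigma$ is shifted by two places and $\varphi$ is shifted accordingly. Complex conjugation of $a$ corresponds to
\begin{equation}\label{rev}
\sigma_j\mapsto\sigma_{-1-j},\qquad(\varphi,\theta)\mapsto-(\varphi,\theta),\qquad q_+\leftrightarrow q_- .
\end{equation}

\subsection{Selection of the sequences}

Let $\mathcal Z$ be the set of nonzero wave numbers other than the $\pm k_j$. Put $\vartheta=(\varphi,\theta)\in\mathbb R\times\mathbb T^3$ and $v=(y,q_+,q_-,z)$, where $y\in\mathbb R^4$ and $z=(z_k)_{k\in\mathcal Z}$, $z_{-k}=\bar z_k$. All variables are complexified below. We consider systems
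\begin{equation}\label{sys}
\dot\vartheta=\omega+P^\vartheta,\qquad\dot v=\Lambda v+\mathcal D(P^c)v+P^v,\qquad\Lambda=\operatorname{diag}(0,\lambda,-\lambda,i\Omega_k).
\end{equation}
Here $\mathcal D$ acts on $z$ only, $\omega=(\omega_0,\omega')$ and $\Lambda$ depend on a parameter $\xi\in\mathbb C^5$, and $P$ depends on $(\sigma,\vartheta,v,\xi)$. Each term is real, and is reversible under (\ref{rev}) together with $z_k\mapsto z_{-k}$.

For $K$ a power of two, put $N=K^{10}$, $h=K^{-50}$, $\delta=K^{-A}$ and
\[
\|v\|_K^\pm=|y|+|q|+\sum(1+|k|)^{s+\rho}(1+|k|/K)^{\pm\rho}|z_k| .
\]
The norm $\|v\|_{s+\rho}$, without the last weight, lies between these two. We say that (\ref{sys}) has \emph{level} $K$ if the following hold.
\begin{enumerate}
\item[(a)] The sequence $\sigma$ ranges over the set $\Sigma$ of all concatenations of words from a set $\mathcal A\subset\{\pm1\}^N$, starting at multiples of $N$. The set $\mathcal A$ is closed under reversal. With $S$ the shift, $P(S^N\sigma,\varphi)=P(\sigma,\varphi+N)$.
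\item[(b)] On a polydisc of radius $h$ with real centre, $\omega$ and $\Lambda$ are holomorphic, $|\omega_0-1|\le\frac12$, $\Re\lambda\ge1$ and $|D\lambda|\le K$. The derivatives of $\omega-(\xi_1,\dots,\xi_4)$ and of all $\Omega_k-k^3\xi_5$ are at most $(100n)^{-3}$.
\item[(c)] On this polydisc, for $|\Im\vartheta|<1/K$ and $\|v\|_K^-<1$, the function $P$ is holomorphic and
\[
|P|\le\delta,\qquad|P(\sigma)-P(\sigma')|\le\delta e^{-\mathrm{dist}/N}.
\]
Here $P^v$ is measured in $\|\cdot\|_K^+$, and $\mathrm{dist}$ is the distance from $\Re\varphi$ to $\{j+\frac12:\sigma_j\neq\sigma_j'\}$.
\end{enumerate}
No upper bound is imposed on $\omega'$ or $\Omega_k$.

\begin{proposition}\label{kam}
There is an absolute integer $A$ such that, for $\rho=4A$, any $n,s$ and all large $K$, the following holds. Let (\ref{sys}) have level $K$, with $\Sigma=\{\pm1\}^{\mathbb Z}$ and $P(S^2\sigma,\varphi)=P(\sigma,\varphi+2)$. Let the bounds (b) hold with a margin of a factor two. Then for some real $\xi$ there is an invariant set of global real solutions, compact in $\|\cdot\|_{s+\rho}$ modulo $(\sigma,\varphi+2)\sim(S^2\sigma,\varphi)$, such that:
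\begin{enumerate}
\item $\vartheta(t)=\vartheta^0+\omega^\infty t+O(\delta^{1/2})$ and $v(t)=O(\delta^{1/2})$, uniformly in $t$;
\item for every $j$, the solutions with $\vartheta^0=0$ realize at least $2^j$ words $(\sigma_0,\dots,\sigma_{2j-1})$;
\item along each solution the variational equation has a solution $e^{\lambda^\infty t}(\mathbf e_++O(\delta^{1/2}))$, $t\ge0$, where $\mathbf e_+$ is the unit vector of $q_+$.
\end{enumerate}
The constants $\omega^\infty$ and $\lambda^\infty$ are within $\delta^{1/2}$ of $\omega(\xi)$ and $\lambda(\xi)$.
\end{proposition}

\begin{proof}
Let $K'$ be the power of two in $[K^{5/4},2K^{5/4})$, and let $N',h',\delta'$ correspond to it. Then $N'/N\ge K'^2$ and $h'\le hK'^{-10}$. We pass from level $K$ to level $K'$. Constants $C$ may depend on $n,s,A$. The exponents in $K^{O(1)}$ do not.

\emph{Step 1: the linear equations.} Write $\partial=\omega\cdot\partial_\vartheta$. We solve, approximately,
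\begin{equation}\label{homol}
\begin{aligned}
\partial f&=P^\vartheta|_{v=0}-\hat\omega,&\qquad\partial g-\Lambda g&=P^v|_{v=0}-\hat g,\\
\partial b&=P^c|_{v=0}-\hat c,&\partial G-[\Lambda,G]&=\partial_vP^v|_{v=0}-\hat\Lambda .
\end{aligned}
\end{equation}
The terms with hats depend only on $\xi$. The vector $\hat g$ has only $y$-components, and $\hat\Lambda$ is diagonal outside its $yy$-block.

We discard the harmonics $e^{i\ell\cdot\theta}$ with $|\ell|>K'$, and the rows and columns with $|k|>K'$. On $|\Im\vartheta|<2/K'$, in the norms of level $K'$, this costs at most $C\delta(K/K')^\rho\le C\delta^2$. In the basis normalized by $\|\cdot\|_{s+\rho}$, there remain at most $CK'^5$ scalar equations
\[
\partial_\varphi F-\zeta F=E(\sigma,\varphi,\xi)-E_*(\xi).
\]
The function $E$ obeys (c) with $C\delta$ in place of $\delta$. The number $\omega_0\zeta$ is $-i\ell\cdot\omega'$ plus nothing, an eigenvalue of $\Lambda$, or a difference of two eigenvalues.

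If $|\zeta|\ge K'$ at the centre of the polydisc, then $|\zeta|\ge K'/2$ throughout. Take $F=-\sum_{j<\rho}\zeta^{-j-1}\partial_\varphi^jE$ and $E_*=0$. The residual $\zeta^{-\rho}\partial_\varphi^\rho E$ is $O(\delta^2)$.

In all other cases $|D\zeta|\le CK'^3$, so $\zeta$ varies by much less than $1/N'$ on the polydisc. If $\lambda$ does not cancel from $\zeta$, then $|\Re\zeta|\ge\frac14$. We then take $E_*=0$ and the unique bounded solution, given by the usual integral along a horizontal half-line.

The remaining equations have
\[
\omega_0\zeta=i(\Omega_k-\Omega_l-\ell\cdot\omega'),\qquad k,l\in\mathcal Z\cup\{0\},\quad\Omega_0=0,
\]
and $|\Re\zeta|\le1/N'$. Call them \emph{neutral} if $\ell=0$ and $k=l$, and \emph{oscillatory} otherwise.

\emph{Step 2: the parameter.} For an oscillatory equation, let $2\pi ij/N'$ be the point of $2\pi i\mathbb Z/N'$ nearest to $\zeta$ at the centre. By (b), the gradient of
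\[
\Omega_k-\Omega_l-\ell\cdot\omega'-2\pi j\omega_0/N'
\]
is the vector $(-2\pi j/N',-\ell,k^3-l^3)$, up to a small relative error. This vector has length at least $n^{-3}$. So the function is smaller than $hK'^{-6}$ only on a fraction $CK'^{-6}$ of the real cube of radius $h/4$. There are $CK'^5$ such functions, so some point of the cube avoids all these sets. Take it as the new centre. The gradients are $O(K'^3)$, so on the polydisc of radius $2h'$ about it,
\begin{equation}\label{div}
|e^{-\zeta N'}-1|^{-1}\le K^{O(1)} .
\end{equation}

\emph{Step 3: the words.} Fix a concatenation $\mathsf b$ of $K'$ words of $\mathcal A$, and let a bar denote reversal. Consider all words $\mathsf u=\mathsf b\,\mathsf x\,\bar{\mathsf b}$ of length $N'/2$, where $\mathsf x$ is a concatenation of words of $\mathcal A$. For each neutral or oscillatory equation put
\[
I(\mathsf u)=\int_0^{N'/2}e^{-\zeta\varphi}E(\dots\mathsf u\mathsf u\mathsf u\dots,\varphi,\xi)\,d\varphi .
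\]
This function of $\xi$ is holomorphic and bounded by $CN'\delta$. On the new polydisc it is determined, up to $\delta^2$, by $C(\log K')^5$ Taylor coefficients, each given to $C\log K'$ binary places.

Thus the words $\mathsf u$ fall into at most $\exp(CK'^5\log^6K')$ classes, such that within a class all the $I(\mathsf u)$ and $I(\bar{\mathsf u})$ agree up to $\delta^2$. Let $\mathcal U$ be the largest class, and set
\[
\mathcal A'=\{\mathsf u_1\bar{\mathsf u}_2:\ \mathsf u_1,\mathsf u_2\in\mathcal U\}.
\]
This set is closed under reversal. There are $|\mathcal A|^{N'/2N-2K'}$ words $\mathsf u$, and $N'=K'^{10}$. Hence
\begin{equation}\label{ent}
\frac{\log|\mathcal A'|}{N'}\ge\frac{\log|\mathcal A|}N-\frac C{K'} .
\end{equation}
In a sequence of $\Sigma'$, every half-word is preceded by $\bar{\mathsf b}$ and followed by $\mathsf b$. By (c), the more distant symbols change its integral by at most $CN'\delta e^{-K'}$. Therefore
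\begin{equation}\label{const}
\int_0^{N'}e^{-\zeta\varphi}E(\sigma,\varphi,\xi)\,d\varphi=I_*(\xi)+O(\delta^2)\qquad\text{for all }\sigma\in\Sigma',
\end{equation}
where $I_*$ is the value of the integral at one fixed sequence of $\Sigma'$.

\emph{Step 4: the solution.} For a neutral equation put $E_*=I_*/N'$ and $F_*=0$. For an oscillatory one put $E_*=0$ and $F_*=I_*/(e^{-\zeta N'}-1)$. Let $F_j$ be the solution with $F_j(jN')=F_*$. By (\ref{const}),
\[
F_{j-1}-F_j=r_je^{\zeta(\varphi-jN')},\qquad|r_j|\le C\delta^2 .
\]
With $\Theta=\frac12(1+\tanh)$, define for $jN'\le\Re\varphi<(j+1)N'$
\[
F=F_j+\sum_{l\in\mathbb Z}r_le^{\zeta(\varphi-lN')}\big(\mathbf 1_{l\le j}-\Theta(\varphi-lN')\big).
\]
This function is holomorphic for $|\Im\varphi|<2/K'$ and has the shift property in (a). By (\ref{div}) it is bounded by $K^{O(1)}\delta$. Its residual is $-\sum r_le^{\zeta(\varphi-lN')}\Theta'(\varphi-lN')=O(\delta^2)$.

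The difference estimate in (c) also holds for $F$ and for the residual, with these sizes and with $N'$ in place of $N$. Indeed, suppose $\sigma$ and $\sigma'$ agree up to a distance $d$ from the block that defines $r_l$. Then
\[
|r_l(\sigma)-r_l(\sigma')|\le C\min(\delta^2,N'\delta e^{-d/N})\le C\delta^2e^{-d/N'} .
\]
For the two solutions found in Step 1 the difference estimate is immediate.

We have solved (\ref{homol}) on $\Sigma'$ with $f,b,g,G$ of size $K^{O(1)}\delta$ and residuals of size $K^{O(1)}\delta^2$. The terms with hats have entries $O(\delta)$ on the old polydisc. The set $\Sigma'$ is invariant under reversal, so we may average the solution over reality and reversibility. A reversible field $\dot y=\hat g+\hat\Lambda y$ is zero. So after averaging, $\hat g=0$, the $yy$-block of $\hat\Lambda$ vanishes, and $\Lambda'=\Lambda+\hat\Lambda+\mathcal D(\hat c)$ has the form (\ref{sys}).

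\emph{Step 5: the change of variables.} Substitute
\[
\Psi:\quad\vartheta\to\vartheta+f(\vartheta),\qquad v\to e^{\mathcal D(b(\vartheta))}\big(v+g(\vartheta)+G(\vartheta)v\big).
\]
The new equations are $\dot\vartheta=\omega+\mathcal Y$ and $\dot v=\Lambda v+\mathcal D(c^+)v+(1+G)^{-1}\mathcal V$, where
\begin{align*}
\mathcal Y&=(1+Df)^{-1}(P^\vartheta\circ\Psi-\partial f),\qquad c^+=P^c\circ\Psi-\partial b-Db\,\mathcal Y,\\
\mathcal V&=e^{-\mathcal D(b)}P^v\circ\Psi-(\partial g-\Lambda g)-(\partial G-[\Lambda,G])v\\
&\quad+\mathcal D(c^+)g+[\mathcal D(c^+),G]v-(Dg+DG\,v)\mathcal Y .
\end{align*}
The large quantities $\omega'$ and $\Lambda$ enter only through the left sides of (\ref{homol}). For $|\Im\vartheta|<1/K'$ and $\|v\|_{K'}^-<\delta^{1/2}$, Cauchy's inequalities give
\[
|\mathcal Y-\hat\omega|+|c^+-\hat c|\le K^{O(1)}\delta^{3/2},\qquad\|(1+G)^{-1}\mathcal V-\hat\Lambda v\|_{K'}^+\le K^{O(1)}\delta^2 .
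\]
The same bounds hold if the data ($P$, the solution and the residuals) are replaced by their value at $\sigma$ plus $t$ times their increment to $\sigma'$, for complex $|t|\le e^{\mathrm{dist}/N'}$. The Schwarz lemma then gives the difference estimate.

Now rescale $v$ by $\delta^{1/2}$. The new perturbation has size $K^{O(1)}\delta^{3/2}$, which is less than $\delta'$ if $A$ is a large absolute constant. The quantities in (b) change by at most $C\delta/h$. These changes are summable, so the step can be repeated indefinitely.

\emph{Step 6: the limit.} The centres of the polydiscs converge to a real $\xi$, and the frequencies converge to $\omega^\infty$ and $\lambda^\infty$. Let $\Sigma_j$ and $N_j$ belong to the $j$-th level. Let $\hat\Sigma$ be the compact set of all $\sigma$, together with compatible even residues $m_j\bmod N_j$, such that $S^{m_j}\sigma\in\Sigma_j$ for all $j$. The shift $S^2$ acts on it.

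By (\ref{ent}), the union of the even shifts of $\Sigma_j$ has entropy at least $\frac12\log2$ per symbol. By submultiplicativity it realizes at least $2^l$ words $(\sigma_0,\dots,\sigma_{2l-1})$. These finite sets of words decrease with $j$. By compactness, $\hat\Sigma$ also realizes at least $2^l$ words.

For a point of $\hat\Sigma$, the $j$-th change of variables is defined by evaluating it at $(S^{m_j}\sigma,\varphi-m_j)$. Undo the rescalings of $v$. The changes of variables are affine in $v$. On real $\vartheta$ their coefficients differ from those of the identity by $K_j^{O(1)}\delta_j$ in $C^3$, with respect to the norm $\|\cdot\|_{s+\rho}$. Hence their compositions $\Psi^{(j)}$ converge in $C^2$, uniformly on $\hat\Sigma$, to a map within $\delta^{1/2}$ of the identity.

The curves $\Psi^{(j)}(\vartheta^0+\omega^{(j)}t,0)$ solve the original system with an error $O(\delta_j)$. Their limits are global mild solutions. Modulo the stated identification, they fill a continuous image of $\hat\Sigma\times[0,2]\times\mathbb T^3$. This proves the compactness and statements 1 and 2.

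Finally consider the Jacobian of the $j$-th perturbation at $v=0$, with $v$ not rescaled. All its blocks tend to zero, except possibly $\partial_vP^\vartheta$. The new angles do not depend on $v$, so this block is the original one multiplied by bounded factors, and it is $O(\delta)$. Take the variation $e^{\lambda^{(j)}t}\mathbf e_+$ in $v$, and obtain the variation in $\vartheta$ by integrating this block. The latter is $O(\delta e^{\lambda^{(j)}t})$. The image under $D\Psi^{(j)}$ solves the original variational equation with an error that tends to zero on bounded time intervals. Gronwall's inequality gives statement 3.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Take $A$ and $\rho$ from Proposition \ref{kam}. We may assume that $s$ is large enough for Lemma \ref{reg}. The functions $W(a)$ and $\mathcal F(W(a))$ contain only modes $|k|\le360$. So (\ref{par}) holds also for equation (\ref{w}). Write $w=W(a)+z$, where $a$ consists of the five Fourier coefficients $w_{k_j}=u_{k_j}$ and $z$ is supported in $\mathcal Z$. Then
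\begin{align*}
a_t&=X(a)+O(|a|^{61}+\|z\|_s),\\
z_t&=\mathcal Lz+\mathcal D(c)z+B(a,z)+O(|a|^2\|z\|_s+\|z\|_s^2+|a|^{61}).
\end{align*}
The bilinear term $B$ and the last remainder are bounded in $\ell^1_{s+2\rho}$.

The term $B$ couples $z_k$ to $z_{k\pm k_j}$. For $l=\pm k_j$, both roots $k$ of $k^2+kl+l^2=3$ are among the $\pm k_i$. So for $k\in\mathcal Z$ the last factor in (\ref{tri}) has modulus at least $n^{-2}$, and the divisors stay bounded below for $\chi$ near $5$. A substitution $z\to z+\tilde B(a,z)$ therefore removes $B$ and preserves the form of the equations.

Let $T_*$ be the value of $T$ at the base point. Treat $(y^0,\nu)$ near this point as parameters, and put
\[
a=\ep\,\Gamma^\sigma(\vartheta,y^0+\ep^{20}y,\ep^{20}q),\qquad z\to\ep^{40}z .
\]
Use $\ep t/T_*$ as the time. By (\ref{chart}) we obtain a system (\ref{sys}) with
\begin{gather*}
\omega_0=\frac{T_*}T,\qquad\omega'=T_*\Big(\frac{\hat\psi}T+\frac{\theta_*}\ep\Big),\qquad\lambda=T_*\Big(\gamma+\frac{\log|\mu|}T\Big),\\
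\Omega_k=\frac{T_*}\ep(k^5-5k^3)+T_*\nu k^3 .
\end{gather*}
For large $C_*$ we have $\lambda\asymp T_*$.

The errors in the equations for $\vartheta,y,q$ are $T_*\ep^{-20}O(\ep^{-16+40}+\ep^{-8+38})=O(T_*\ep^4)$. The term $P^c$ and the error in the equation for $z$ are $O(T_*\ep)$. Let $K$ be the largest power of two with $K^{-A}\ge\ep^{2/3}$. It exceeds every fixed power of $T_*$ as $\ep\to0$. Together with the properties of $\Gamma^\sigma$, this gives (a) and (c).

Take $\xi=(\omega,T_*\nu)$. Up to additive constants, the functions $\omega_0$, $\omega_1-4T_*\nu$, $\omega_2/T_*$, $\omega_3/T_*$ converge as $\ep\to0$ to
\[
\varpi_0/\varpi_0^*,\qquad2\psi_1\varpi_0/\varpi_0^*,\qquad\varpi_2,\qquad\varpi_3 .
\]
Here the limits are computed for (\ref{X0}), and $\varpi_0^*$ is the value at the base point. The convergence is uniform on a fixed complex neighbourhood. By (\ref{twist}) and $\partial\psi_1/\partial y_2\ne0$, the limit is a local diffeomorphism in $y^0$. So $(y^0,\nu)$ is a holomorphic function of $\xi$, with bounded derivative, on a polydisc of fixed radius. Hence (b) holds with the required margin.

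Proposition \ref{kam} now gives a compact invariant set for (\ref{u}), of size $O(\ep)$. Add all translates of its elements. The resulting set $\mathcal K$ is invariant for (\ref{kdv2}).

\emph{Proof of (i).} The period in the original variables is $2\pi n\sqrt\beta/\kappa$. Let $L_*$ be its value at $\kappa_*$. Given a large $L$, choose $\kappa$ so that this period equals $L/\lfloor L/L_*\rfloor$. Then $0\le\kappa_*-\kappa=O(1/L)$. Put $\eta_L=(19\kappa^2-12)/(30\alpha)$. The mean is $\bar\eta=\eta_L-19\kappa^2\ep\nu/(150\alpha)<0$, and (i) follows.

\emph{Proof of (ii).} Take the solutions with $\vartheta^0=0$. At the time when $\omega_0^\infty t=j+\frac12$, their amplitudes are
\[
a=\ep\big[R_\theta\operatorname{diag}(\sigma_j,1,1,1,1)H(0)+o(1)\big],
\]
with the same $\theta$ for all of them. All five components of $H(0)$ are bounded away from zero.

No translation changes the sign of $a_1$ and fixes $a_3$ and $a_4$. Such a translation would be by $\pi m$, with $m$ odd and with $k_3m$, $k_4m$ even integers. But then $3m^2=m^2(k_3^2+k_3k_4+k_4^2)$ would be even.

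So two solutions with different $\sigma_j$ satisfy $M_1\ge\ep/C$ at that time, however they are translated. One symbol takes a time of order $|\log\ep|/\ep$ in the original variables. Statement 2 of Proposition \ref{kam} now gives exponentially many separated trajectories, at the rate claimed in (ii).

\emph{Proof of (iii).} Let $\phi$ be the initial value of the variation in statement 3, written in the original variables. It has zero mean. Its exponent $\lambda$, in the original time, is of order $\ep$. Returning from (\ref{u}) to (\ref{kdv2}) adds to the variation a multiple of $u_x$. The coefficient is a time integral of the variation of $\langle u^2\rangle$, so it is $O(e^{\lambda t})$. This gives the upper bound.

A translation acts on $a=\ep\Gamma^\sigma$ only by shifting $\theta$. So the $q_+$-component of the variation is still at least $\frac12e^{\lambda t}$. Since $D\Gamma^\sigma$ has a bounded inverse, one of the five Fourier coefficients of the variation is at least $e^{\lambda t}/C_\ep$. This bounds its $L^1$ and $L^2$ norms from below, and (iii) follows. \hfill$\square$

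\medskip
We conclude that the KdV2 equation has motions with positive entropy and with exponential divergence of trajectories for all time, and that they occur arbitrarily close to the state of rest. The theorem does not say that these motions are typical, and it does not treat the particular Gaussian data of \cite{KR}. The resonant wave numbers have $\beta k^2$ of order one, so the result concerns equation (\ref{kdv2}) itself and not the water-wave problem from which it is derived.

\end{document}
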